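\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbA}{\mathbb A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calP}{\mathcal P}
\newcommand{\calS}{\mathcal S}
\newcommand{\calV}{\mathcal V}
\newcommand{\bd}{\mathbf d}
\newcommand{\ri}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{Tr}

\begin{document}
\title[Large $N$ Yang--Mills Theory on the Cylinder]{The Large $N$ Limit of Two-Dimensional Yang--Mills Theory on the Cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

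\begin{abstract}
Motivated by the master field on surfaces with boundary and by the large deviations of unitary Brownian motion, we study $U(N)$ Yang--Mills theory on a cylinder with prescribed boundary holonomies. We prove the variational formula for the limiting free energy that Gross and Matytsin predicted in 1995. It holds for every area and all boundary holonomies, with a uniform error $O(\log N/N)$. The proof treats the limit as a vanishing viscosity problem for a mean field game with local coupling, and smooths the optimizer of each problem into a competitor for the other. We deduce that the spectrum of the unitary Brownian bridge between arbitrary conjugacy classes concentrates at an algebraic rate, and that the spectral measure of unitary Brownian motion satisfies a full large deviation principle. We close with some open problems.
\end{abstract}
\maketitle

\section{Introduction}\label{S1}

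Two-dimensional Yang--Mills theory describes a random connection on a surface through its holonomies, which are random elements of a compact group indexed by loops. It is solved by the heat kernel of the group \cite{Mig}, and it has a rigorous construction that allows boundary conditions \cite{Levy03}. When the group is $U(N)$ and $N\to\infty$, the holonomies are expected to have deterministic spectra, and the logarithm of the partition function is expected to grow like $N^2$.

On a cylinder of area $T>0$ with boundary holonomies conjugate to $A,B\in U(N)$, the partition function is
\begin{equation}\label{Z}
Z_N(T;A,B):=\int_{U(N)}p_T(AWB^{-1}W^{-1})\,dW=\sum_\lambda e^{-Tc_\lambda/2N}\chi_\lambda(A)\overline{\chi_\lambda(B)} .
\end{equation}
Here $dW$ is the Haar probability measure, and $p_t$ is the heat kernel of $\frac1{2N}\Delta_G$, where $\Delta_G$ is the Laplacian for the metric $\tr X^*Y$. The sum runs over the irreducible characters, and $-c_\lambda$ is the eigenvalue of $\Delta_G$ on $\chi_\lambda$. The disc is the case $A=I$, and the sphere is the case $A=B=I$.

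Let $\bbT:=\bbR/2\pi\bbZ$, and let $\mu_A$ be the empirical measure of the eigenangles of $A$. Gross and Matytsin \cite{GM} predicted that if $\mu_A\to\mu$ and $\mu_B\to\nu$, then $N^{-2}\log Z_N$ tends to
\begin{equation}\label{G}
\calG_T(\mu,\nu):=\frac T{24}-\frac12\big(\calS_T(\mu,\nu)+\Sigma(\mu)+\Sigma(\nu)\big).
\end{equation}
In this formula $\Sigma(\mu):=\iint\log|e^{\ri x}-e^{\ri y}|\,d\mu(x)d\mu(y)$, and $\calS_T(\mu,\nu)$ is the minimum of
\begin{equation}\label{B}
\calB(m,w):=\int_0^T\!\!\int_\bbT\Big(\frac{w^2}m+\frac{\pi^2}3m^3\Big)dxdt
\end{equation}
subject to $\partial_tm+\partial_xw=0$, $m_0=\mu$ and $m_T=\nu$. The formal optimality conditions are $w=-m\partial_xu$ and
\[
-\partial_tu+\tfrac12(\partial_xu)^2=\tfrac{\pi^2}2m^2,\qquad \partial_tm-\partial_x(m\,\partial_xu)=0 .
\]
This is a first-order mean field game (MFG) with local coupling, in its planning form \cite{OPS}. It is equivalent to the complex Burgers equation for $-\partial_xu+\ri\pi m$, which is how it appears in \cite{GM}.

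In this paper, we prove \eqref{G} for all areas and all boundary data, and we bound the error uniformly in $A$ and $B$. Two questions in probability motivate the problem.
\begin{enumerate}
\item The large $N$ limit of the traces of holonomies is called the master field. It has been constructed on the plane \cite{Levy17} and on the sphere \cite{DN,Hall}; see \cite{DL} for closed surfaces of higher genus. On the sphere, the Makeenko--Migdal equations reduce general loops to simple ones, and simple loops require a separate analysis. On a disc with prescribed boundary holonomy, a simple loop is described by the Brownian bridge on $U(N)$ from $I$ to a general conjugacy class. Its density is a ratio of the partition functions \eqref{Z}.
\item The spectral measure of unitary Brownian motion has a deterministic limit \cite{Biane}, and a large deviation upper bound was proved in \cite{CDG}. The transition density of the spectrum is again \eqref{Z}, so \eqref{G} identifies the cost of every deviation.
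\end{enumerate}

Let us describe what was known. For $A=B=I$, the terms in \eqref{Z} are positive and define a discrete Coulomb gas. This case exhibits the Douglas--Kazakov phase transition \cite{DK} and is well understood \cite{BS,LM,LW,DN}. Zelditch \cite{Zel} used Macdonald's identities to evaluate the $SU(N)$ partition function when one holonomy has equally spaced eigenvalues, and he questioned the prediction on that basis.

The flat analogue of \eqref{Z} is the Harish-Chandra--Itzykson--Zuber integral. Its asymptotics were predicted by Matytsin \cite{Mat} and proved by Guionnet and Zeitouni \cite{GZ} and Guionnet \cite{Gui}; see \cite{BGH,GH,Nov,MM} for later developments. These asymptotics can be used to evaluate character sums at positive definite arguments \cite{GMa}. At unitary arguments the characters oscillate, and Tate and Zelditch \cite{TZel} disproved the character asymptotics that analytic continuation suggests. We know of no earlier proof, for general $A$ and $B$, that $N^{-2}\log Z_N$ converges.

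Our approach comes from the work of Tang and Zhang \cite{TZ} on vanishing viscosity for MFGs, which builds on \cite{Bre,PS}. For local couplings, they mollify a minimizer of the inviscid problem to obtain a competitor for the viscous one. They then use coercivity to turn the resulting bound on the values into a rate for the solutions. For nonlocal couplings, they control a viscous term by a one-sided bound on second derivatives. We use all three devices, with $1/N$ in the role of the viscosity. The results are as follows.
\begin{enumerate}
\item[(a)] {\bf Free energy}. The functional $\calG_T$ extends to a Lipschitz function $\calF_T$ of arbitrary pairs of probability measures, and
\[
\big|\log Z_N(T;A,B)-N^2\calF_T(\mu_A,\mu_B)\big|\le C\,N\log N
\]
for all $A,B\in U(N)$, where $C$ depends only on $T$ (see Theorem \ref{T.main}). The spectra may have atoms or gaps, and critical areas are allowed.

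For the lower bound on $Z_N$, we average a minimizer of \eqref{B} over cells of mass $1/N$ and insert the resulting path into a Harnack inequality. For the upper bound, we mollify the mean spectral density of the Brownian bridge at the time-dependent scale $\sqrt{t(T-t)/N}$. The Pauli principle produces the term $m^3$, and the cost of the mollification is controlled by an entropy. Neither bound uses the character expansion term by term, or any regularity of the minimizer.

\item[(b)] {\bf Holonomies}. The spectral measure of the holonomy around the cylinder is within $O((\log N/N)^{1/5})$ of a deterministic measure with high probability (see Theorem \ref{T.hol}). This includes every simple loop in a disc with arbitrary boundary holonomy. We also obtain a full large deviation principle for the spectral measure process of unitary Brownian motion, from arbitrary initial data (see Corollary \ref{C.ldp}).
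\end{enumerate}
We treat only the group $U(N)$, and we do not claim that these rates are optimal.

Section \ref{S2} collects notation and preliminary estimates. Sections \ref{S3} and \ref{S4} contain the lower and upper bounds, which are combined in Section \ref{S5}. Section \ref{S6} concerns holonomies and large deviations, and Section \ref{S7} lists open problems. Two lemmas are proved in the appendices.

\section{Notation and Preliminaries}\label{S2}

Throughout, $N\ge2$, $G:=U(N)$ and $F_N:=N^{-2}\log Z_N$. The constants $C$ depend only on $T$, except in Section \ref{S6}, where they may also depend on a given $t\in(0,T)$. We write $\calP$ for the compact space of probability measures on $\bbT$ with the $1$-Wasserstein distance $\bd$. The subset $\calP_N$ consists of the measures with density at most $N$. Let $g_s$ be the centered Gaussian density of variance $s$ on $\bbR$, and let $\gamma_s:=\sum_ng_s(\cdot+2\pi n)$. Note that $\gamma_s\le1+s^{-1/2}$.

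\subsection{The heat kernel}
We identify $x\in\bbR^N$ with $\mathrm{diag}(e^{\ri x_1},\dots,e^{\ri x_N})\in G$, and set
\[
D(x):=\prod_{i<j}2\sin\frac{x_j-x_i}2,\qquad\bbA_N:=\{x_1<\dots<x_N<x_1+2\pi\}.
\]
Points of $\bbA_N$ are extended to sequences by $x_{i+N}=x_i+2\pi$. We use Weyl's classical formulas. If $f$ is a smooth function on $G$ that is invariant under conjugation, then $|\nabla f|^2=\sum_i(\partial_if)^2$ and
\begin{gather}
\int_Gf=\frac1{N!(2\pi)^N}\int_{\bbT^N}fD^2dx,\label{W1}\\
\Delta_Gf=\Delta f+\sum_{i<j}\cot\frac{x_i-x_j}2(\partial_if-\partial_jf)=\frac1D\Big(\Delta+\frac{N^3-N}{12}\Big)(Df).\label{W2}
\end{gather}
The function $Z_N(t;A,B)$ is positive and symmetric in $A,B$. It solves the heat equation in $(t,A)$, has integral $1$ in $A$, and satisfies the semigroup property. For $x,y\in\bbA_N$, put
\begin{equation}\label{K}
K_t(x,y):=(2\pi)^{-N}e^{-t(N^2-1)/24}D(x)D(y)Z_N(t;x,y).
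\end{equation}
Then $\partial_tK=\frac1{2N}\Delta_xK$ by \eqref{W2}. Weyl's character formula, the Cauchy--Binet formula and Poisson summation give
\begin{equation}\label{det}
K_t(x,y)=\det\Big[\sum_{n\in\bbZ}(-1)^{n(N-1)}g_{t/N}(x_i-y_j+2\pi n)\Big]_{i,j}.
\end{equation}
For $x=y$ this matrix is positive semidefinite, since its entries are values of a function with positive Fourier coefficients. So Hadamard's inequality yields
\begin{equation}\label{had}
K_t(x,x)\le\gamma_{t/N}(0)^N.
\end{equation}
The finite $N$ counterpart of $\calS_T$ is
\begin{equation}\label{SN}
S_N(a,b):=\frac T{12}-2F_N(T;a,b)-\frac2{N^2}\log D(a)-\frac2{N^2}\log D(b),\qquad a,b\in\bbA_N .
\end{equation}
By \eqref{K}, it differs from $-2N^{-2}\log K_T(a,b)$ by at most $C/N$.

The first inequality below is a case of Hamilton's matrix Harnack estimate \cite{Ham}. We include its short proof.

\begin{lemma}\label{L.semi}
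For all $t>0$, $x\in\bbR^N$, $B\in G$ and $1\le i\le N$,
\begin{equation}\label{semi}
\partial_i^2\log Z_N(t;x,B)\ge-N/t,\qquad|\partial_i\log Z_N(t;x,B)|\le\pi N/t.
\end{equation}
Consequently, $|F_N(t;\cdot,\cdot)|\le\pi^2/t$ and
\begin{equation}\label{lip}
|F_N(t;A,B)-F_N(t;A',B')|\le\frac\pi t\big(\bd(\mu_A,\mu_{A'})+\bd(\mu_B,\mu_{B'})\big).
\end{equation}
\end{lemma}
\begin{proof}
The function $u:=\log Z_N(t;\cdot,B)$ solves $2N\partial_tu=\Delta_Gu+|\nabla u|^2$. Let $X$ be a left-invariant vector field of unit length, and let $R:=XXu$. Since $X$ is a Killing field,
\[
2N\partial_tR=\Delta_GR+2\nabla u\cdot\nabla R+2|\nabla Xu|^2\ge\Delta_GR+2\nabla u\cdot\nabla R+2R^2 .
\]
Comparing $R$ with $-N/(t-t_0)$ and letting $t_0\to0$ gives $R\ge-N/t$. The choice $X=\ri E_{ii}$, with $E_{ii}$ a diagonal matrix unit, gives the first bound in \eqref{semi}.

If $f$ is $2\pi$-periodic and $f''\ge-L$, then $f(x)=f(x\pm2\pi)\ge f(x)\pm2\pi f'(x)-2\pi^2L$. This gives the second bound. Matching the eigenangles optimally, we obtain \eqref{lip}. Finally, $F_N(t;\cdot,B)$ vanishes somewhere because $Z_N$ has integral $1$, and $\bd\le\pi$.
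\end{proof}

\subsection{The optimization problem}
A pair $(m,w)\in L^3\times L^1$ on $(0,T)\times\bbT$ is \emph{admissible} if $t\mapsto m_t$ is a continuous curve in $\calP$ on $[0,T]$, and $\partial_tm+\partial_xw=0$ in distributions. Where $m=0$, we read $w^2/m$ as $0$ if $w=0$ and as $+\infty$ otherwise. Then $\calS_T(\mu,\nu)\in[0,\infty]$ is the infimum of $\calB$ over admissible pairs with $m_0=\mu$ and $m_T=\nu$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{hol}
\bd(m_s,m_t)^2\le(t-s)\int_s^t\!\!\int_\bbT\frac{w^2}m\qquad\text{for }s<t.
\end{equation}

\begin{lemma}\label{L.S}
The function $\calS_T$ is lower semicontinuous on $\calP^2$, and the infimum is attained when it is finite. Convolution of $(m,w)$ with $\gamma_s$ in space does not increase $\calB$.
\end{lemma}
\begin{proof}
A bound on $\calB$ bounds $m$ in $L^3$ and, by H\"older's inequality, $w$ in $L^{3/2}$. By \eqref{hol}, it also makes the curves equicontinuous. The integrand of $\calB$ is convex and lower semicontinuous. So the direct method gives the first two claims, and Jensen's inequality gives the last.
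\end{proof}

We say that $\mu$ has \emph{finite energy} if $\Sigma(\mu)>-\infty$. Recall that $\Sigma(\mu)=-\sum_{k\ge1}|\hat\mu(k)|^2/k$. Thus $\Sigma\le0$, $\Sigma$ is upper semicontinuous, and $\Sigma(\mu*\gamma_s)\to\Sigma(\mu)$ as $s\to0$.

A \emph{quantile function} of $\mu$ is a nondecreasing map $Q:\bbR\to\bbR$ with $Q(s+1)=Q(s)+2\pi$ that sends Lebesgue measure on $[0,1]$ to $\mu$, modulo $2\pi$. It is not unique, since its argument can be shifted. Its \emph{cell averages} are
\[
a_i:=N\int_{I_i}Q(s)\,ds,\qquad I_i:=\Big[\frac{i-1}N,\frac iN\Big].
\]

\begin{lemma}\label{L.cell}
Let $a$ be the vector of cell averages of any quantile function of $\mu\in\calP_N$. Then $a_{i+1}-a_i\ge N^{-2}$ for all $i\in\bbZ$, $\bd(\mu_a,\mu)\le2\pi/N$, and
\[
\Big|\frac2{N^2}\log D(a)-\Sigma(\mu)\Big|\le C\,\frac{\log N}N .
\]
\end{lemma}
The proof is in Appendix \ref{AA}.

\section{Large $N$ Limit -- Lower Bound}\label{S3}

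We first bound $K_T$ from below by the action of any deterministic path, by integrating \eqref{semi} in the manner of Li and Yau \cite{LY}. For $z\in\bbA_N$, let
\[
\calV(z):=-\Delta\log D(z)=\sum_{i\ne j}\frac1{4\sin^2((z_i-z_j)/2)} .
\]

\begin{lemma}\label{L.har}
For every path $z\in H^1([0,T];\bbR^N)$ with values in $\bbA_N$,
\[
\log K_T(z(T),z(0))\ge\frac N2\log\frac N{2\pi T}-\frac12\int_0^T\Big(N|\dot z|^2+\frac1N\calV(z)\Big)dt .
\]
\end{lemma}
\begin{proof}
Let $u(t,x):=\log K_t(x,z(0))$. Then $2N\partial_tu=\Delta u+|\nabla u|^2$, and $\Delta u\ge-N^2/t-\calV$ by \eqref{K} and \eqref{semi}. Since $\frac1{2N}|\nabla u|^2+\nabla u\cdot\dot z\ge-\frac N2|\dot z|^2$, we have
\[
\frac d{dt}\Big(u(t,z(t))+\frac N2\log t\Big)\ge-\frac N2|\dot z|^2-\frac1{2N}\calV(z).
\]
As $t\to0$, we have $|z(t)-z(0)|^2/t\le\int_0^t|\dot z|^2\to0$. Moreover, all terms in \eqref{det} other than those with $i=j$ and $n=0$ are exponentially small in $1/t$. Hence $u(t,z(t))+\frac N2\log t\to\frac N2\log\frac N{2\pi}$, and it remains to integrate.
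\end{proof}

Next we construct a path from the continuum minimizer. The link between $\calV$ and $\frac{\pi^2}3\int m^3$ underlies the formal arguments of \cite{Mat,GM}. For cell averages it becomes an exact inequality.

\begin{proposition}\label{P.low}
For all $A,B\in G$ and $\mu,\nu\in\calP_N$,
\[
F_N(T;A,B)\ge\calG_T(\mu,\nu)-\frac\pi T\big(\bd(\mu_A,\mu)+\bd(\mu_B,\nu)\big)-C\,\frac{\log N}N .
\]
\end{proposition}
\begin{proof}
We may assume that $\calS_T(\mu,\nu)<\infty$.

{\bf Step 1}. Fix $\delta>0$, and let $(m,w)$ be the convolution of a minimizer with $\gamma_\delta$. Then $\calB(m,w)\le\calS_T(\mu,\nu)$, the pair is smooth in $x$, and $m$ is bounded above and away from $0$. The function
\[
\Phi(t,x):=\int_0^xm(t,y)\,dy-\int_0^tw(\tau,0)\,d\tau,\qquad x\in\bbR,
\]
satisfies $\partial_x\Phi=m$ and $\partial_t\Phi=-w$. Its inverse $Q(t,\cdot)$ in the second variable is a quantile function of $m_t$, with $\partial_sQ=1/m$ and $\partial_tQ=w/m$ evaluated at $(t,Q)$. Let $z(t)\in\bbA_N$ be the cell averages of $Q(t,\cdot)$. Jensen's inequality gives
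\begin{equation}\label{kin}
|\dot z|^2\le N\int_0^1|\partial_tQ|^2ds=N\int_\bbT\frac{w^2}m .
\end{equation}

{\bf Step 2}. For each integer $k\ge1$,
\[
z_{i+k}-z_i=N\int_{I_i}\int_0^{k/N}\partial_sQ(t,s+r)\,drds
\]
is $k/N$ times an average of $\partial_sQ$. We apply Jensen's inequality to the function $y\mapsto y^{-2}$ and sum over $i$. As $\partial_sQ$ has period $1$, this gives
\[
\sum_{i=1}^N(z_{i+k}-z_i)^{-2}\le\frac{N^3}{k^2}\int_0^1(\partial_sQ)^{-2}ds=\frac{N^3}{k^2}\int_\bbT m^3 .
\]
Now $(2\sin(y/2))^{-2}=\sum_n(y+2\pi n)^{-2}$ and $2\sum_{k\ge1}k^{-2}=\pi^2/3$. Therefore
\begin{equation}\label{pot}
\calV(z)\le2\sum_{k\ge1}\sum_{i=1}^N(z_{i+k}-z_i)^{-2}\le\frac{\pi^2}3N^3\int_\bbT m^3 .
\end{equation}

{\bf Step 3}. Put $a:=z(0)$ and $b:=z(T)$. Lemma \ref{L.har}, \eqref{kin} and \eqref{pot} yield $S_N(a,b)\le\calS_T(\mu,\nu)+C/N$. The points $a$ and $b$ are cell averages of $\mu*\gamma_\delta$ and $\nu*\gamma_\delta$, which belong to $\calP_N$. So \eqref{SN} and Lemma \ref{L.cell} give
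\[
F_N(T;a,b)\ge\frac T{24}-\frac12\big(\calS_T(\mu,\nu)+\Sigma(\mu*\gamma_\delta)+\Sigma(\nu*\gamma_\delta)\big)-C\,\frac{\log N}N .
\]
We replace $(a,b)$ by $(A,B)$ using \eqref{lip} and Lemma \ref{L.cell}, and then let $\delta\to0$.
\end{proof}

\section{Large $N$ Limit -- Upper Bound}\label{S4}

We now turn the optimizer of the finite $N$ problem, which is the Brownian bridge, into a competitor for \eqref{B}. The term $m^3$ comes from the following form of Lieb's coherent state bound \cite{Lieb}, proved in Appendix \ref{AB}.

\begin{lemma}\label{L.pauli}
Let $\Psi$ be a smooth, real, antisymmetric function on $\bbR^N$ with $\Psi(x+2\pi e_i)=(-1)^{N-1}\Psi(x)$ and $\int_{\bbT^N}\Psi^2=1$. Let $m$ be the first marginal of $\Psi^2$. Then for all $s>0$,
\[
\int_{\bbT^N}|\nabla\Psi|^2\ge\frac{\pi^2}3N^3\int_\bbT(m*\gamma_s)^3-\frac N{12}-\frac N{4s}.
\]
\end{lemma}

The last term requires $s$ to be large, while the boundary conditions require it to be very small. We therefore let $s$ depend on time. The identity in Step 3 below, which controls the cost of doing so, is the one used by Baradat and Monsaingeon \cite{BM} for the small noise limit of Schr\"odinger problems. The identity \eqref{nelson} is standard for Schr\"odinger bridges \cite{CGP}.

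\begin{proposition}\label{P.up}
Let $a,b\in\bbA_N$ satisfy $a_{i+1}-a_i\ge N^{-2}$ and $b_{i+1}-b_i\ge N^{-2}$ for all $i\in\bbZ$. Then there are $\mu',\nu'\in\calP$ with smooth densities such that $\bd(\mu',\mu_a)+\bd(\nu',\mu_b)\le CN^{-3}$ and
\[
\calS_T(\mu',\nu')\le S_N(a,b)+C\,\frac{\log N}N .
\]
\end{proposition}
\begin{proof}
Let $\eps:=TN^{-6}$ and $Z:=Z_N(T;a,b)$. For $0<t<T$, define smooth positive functions on $G$ by
\[
\phi_t:=Z_N(t;\cdot,a),\qquad\psi_t:=Z_N(T-t;\cdot,b),\qquad q_t:=\phi_t\psi_t/Z .
\]
Each $q_t$ is a probability density. With $V:=\frac1{2N}\nabla\log(\psi/\phi)$, the heat equation gives
\begin{equation}\label{fp}
\partial_tq=-\operatorname{div}(qV)=\frac1{2N}\Delta_Gq-\frac1N\operatorname{div}(q\nabla\log\psi).
\end{equation}

{\bf Step 1}. We bound the action of the bridge. By \eqref{fp} and the equation for $\psi$,
\[
\frac d{dt}\int_Gq\log\psi=\frac1{2N}\int_Gq|\nabla\log\psi|^2 .
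\]
Reversing time, the same holds for $\phi$ with the opposite sign. The parallelogram law then gives
\begin{equation}\label{nelson}
\frac d{dt}\int_Gq\log\frac\psi\phi=N\int_Gq|V|^2+\frac1N\int_G|\nabla\sqrt q|^2 .
\end{equation}
By Jensen's inequality, the semigroup property, \eqref{K} and \eqref{had},
\begin{align*}
\int_Gq_\eps\log\frac{\phi_\eps}{\psi_\eps}&\le\log\Big(\frac1Z\int_G\phi_\eps^2\Big)=\log\frac{Z_N(2\eps;a,a)}Z\\
&\le-2\log D(a)-\log Z+CN\log N .
\end{align*}
The same bound, with $b$ in place of $a$, holds for $\int_Gq\log(\psi/\phi)$ at time $T-\eps$. Integrating \eqref{nelson} and recalling \eqref{SN}, we get
\begin{equation}\label{act}
\int_\eps^{T-\eps}\Big(\frac1N\int_Gq|V|^2+\frac1{N^3}\int_G|\nabla\sqrt q|^2\Big)dt\le S_N(a,b)-\frac T{12}+C\,\frac{\log N}N .
\end{equation}

{\bf Step 2}. We pass to one particle. By \eqref{W1}, the eigenangles have the symmetric density $\Psi_t^2$ on $\bbT^N$, where $\Psi_t:=(N!(2\pi)^N)^{-1/2}D\sqrt{q_t}$. Let $V_i:=\frac1{2N}\partial_i\log(\psi/\phi)$, and set
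\[
m(t,x_1):=\int\Psi_t^2\,dx_2\cdots dx_N,\qquad w(t,x_1):=\int V_1\Psi_t^2\,dx_2\cdots dx_N .
\]
These functions are smooth. Testing \eqref{fp} against $\frac1N\sum_if(x_i)$ shows that $\partial_tm+\partial_xw=0$. By the Cauchy--Schwarz inequality and symmetry,
\begin{equation}\label{kin2}
\int_\bbT\frac{w^2}m\le\frac1N\int_Gq|V|^2 .
\end{equation}
By \eqref{W2}, $\int_{\bbT^N}|\nabla\Psi|^2=\int_G|\nabla\sqrt q|^2+\frac{N^3-N}{12}$. We apply Lemma \ref{L.pauli} with $s=\sigma(t)$, where
\[
\sigma(t):=\frac{t(T-t)}N,\qquad\rho_t:=m_t*\gamma_{\sigma(t)} .
\]
This gives
\begin{equation}\label{pot2}
\frac{\pi^2}3\int_\bbT\rho_t^3\le\frac1{N^3}\int_G|\nabla\sqrt{q_t}|^2+\frac1{12}+\frac1{4Nt(T-t)} .
\end{equation}
The integral of the last term over $[\eps,T-\eps]$ is at most $C\log N/N$.

{\bf Step 3}. We estimate the cost of the mollification. Put $\bar w_t:=w_t*\gamma_{\sigma(t)}$ and $J:=\bar w-\frac{\sigma'}2\partial_x\rho$, so that $\partial_t\rho+\partial_xJ=0$. The entropy $E(t):=\int_\bbT\rho_t\log\rho_t$ satisfies
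\[
E'=\int_\bbT\frac{\bar w\,\partial_x\rho}\rho-\frac{\sigma'}2\int_\bbT\frac{(\partial_x\rho)^2}\rho .
\]
Expanding the square, and then applying Jensen's inequality to the convolution, we find
\[
\int_\bbT\frac{J^2}\rho=\int_\bbT\frac{\bar w^2}\rho-\sigma'E'-\frac{(\sigma')^2}4\int_\bbT\frac{(\partial_x\rho)^2}\rho\le\int_\bbT\frac{w^2}m-\sigma'E' .
\]
On $[\eps,T-\eps]$ we have $-\log2\pi\le E\le\log(1+\sigma^{-1/2})\le C\log N$, and $|\sigma'|+|\sigma''|\le C/N$. One integration by parts gives $|\int_\eps^{T-\eps}\sigma'E'dt|\le C\log N/N$. Combining this with \eqref{act}, \eqref{kin2} and \eqref{pot2},
\begin{equation}\label{comp}
\int_\eps^{T-\eps}\!\!\int_\bbT\Big(\frac{J^2}\rho+\frac{\pi^2}3\rho^3\Big)\le S_N(a,b)+C\,\frac{\log N}N .
\end{equation}
Stretching $[\eps,T-\eps]$ to $[0,T]$ multiplies the left-hand side by at most $1+4N^{-6}$. Also $S_N(a,b)\le C\log N$, by Lemma \ref{L.semi} and the separation of $a$ and $b$. So the claimed bound on $\calS_T$ holds with $\mu':=\rho_\eps$ and $\nu':=\rho_{T-\eps}$.

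{\bf Step 4}. It remains to locate the endpoints. For smooth $f$ on $\bbT$, \eqref{W2} gives
\begin{equation}\label{gen}
\Big|\frac1{2N}\Delta_G\Big(\frac1N\sum_if(x_i)\Big)\Big|\le\frac12\|f''\|_\infty .
\end{equation}
Together with the second form of \eqref{fp} and with \eqref{semi}, this yields
\[
\Big|\frac d{dt}\int_\bbT f\,m_t\Big|\le\frac12\|f''\|_\infty+\frac\pi{T-t}\|f'\|_\infty .
\]
Moreover, $m_t\to\mu_a$ as $t\to0$. Mollifying a $1$-Lipschitz test function at scale $\sqrt\eps$, we obtain $\bd(m_\eps,\mu_a)\le C\sqrt\eps$. Since $\bd(\rho_\eps,m_\eps)\le\sqrt{\sigma(\eps)}$, it follows that $\bd(\mu',\mu_a)\le CN^{-3}$. The other endpoint is treated in the same way.
\end{proof}

\section{Convergence Rate of the Free Energy}\label{S5}

We can now prove the Gross--Matytsin formula.

\begin{theorem}\label{T.main}
Let $T>0$. There is a unique continuous function $\calF_T:\calP^2\to\bbR$ that equals $\calG_T$ on pairs of measures of finite energy. It satisfies $|\calF_T|\le\pi^2/T$, it is $\frac\pi T$-Lipschitz in each variable, and
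\begin{equation}\label{id}
\calS_T(\mu,\nu)=\frac T{12}-2\calF_T(\mu,\nu)-\Sigma(\mu)-\Sigma(\nu)
\end{equation}
holds in $[0,\infty]$ for all $\mu,\nu\in\calP$. Moreover, there is $C$ depending only on $T$ such that for all $N\ge2$ and $A,B\in U(N)$,
\begin{equation}\label{rate}
\Big|\frac1{N^2}\log Z_N(T;A,B)-\calF_T(\mu_A,\mu_B)\Big|\le C\,\frac{\log N}N .
\end{equation}
\end{theorem}
\begin{proof}
{\bf Step 1}. Fix $\mu,\nu$ with bounded densities. For large $N$ they belong to $\calP_N$, and we let $a^N,b^N$ be cell averages of them. Proposition \ref{P.low} gives
\[
\liminf_{N\to\infty}F_N(T;a^N,b^N)\ge\calG_T(\mu,\nu).
\]
Proposition \ref{P.up} gives $\mu'_N\to\mu$ and $\nu'_N\to\nu$ with $\calS_T(\mu'_N,\nu'_N)\le S_N(a^N,b^N)+o(1)$. By Lemmas \ref{L.S} and \ref{L.cell},
\[
\calS_T(\mu,\nu)\le\frac T{12}-2\limsup_{N\to\infty}F_N(T;a^N,b^N)-\Sigma(\mu)-\Sigma(\nu).
\]
Hence $F_N(T;a^N,b^N)\to\calG_T(\mu,\nu)$. By Lemma \ref{L.semi}, $\calG_T$ is bounded by $\pi^2/T$ and is $\frac\pi T$-Lipschitz in each variable on pairs with bounded densities. Such pairs are dense in $\calP^2$, and we define $\calF_T$ as the continuous extension.

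{\bf Step 2}. Let $\mu,\nu\in\calP$ be arbitrary. Then \eqref{id} holds for $(\mu*\gamma_s,\nu*\gamma_s)$. By Lemma \ref{L.S}, $\calS_T(\mu*\gamma_s,\nu*\gamma_s)\to\calS_T(\mu,\nu)$ as $s\to0$. The terms on the right-hand side of \eqref{id} converge as well, so \eqref{id} holds for $(\mu,\nu)$. In particular, $\calF_T=\calG_T$ on pairs of finite energy.

{\bf Step 3}. Given $A,B\in G$, let $\mu,\nu\in\calP_N$ be the convolutions of $\mu_A,\mu_B$ with the uniform law on an arc of length $1/N$. Proposition \ref{P.low} and the Lipschitz bound on $\calF_T$ give
\[
F_N(T;A,B)\ge\calF_T(\mu_A,\mu_B)-C\,\frac{\log N}N .
\]

{\bf Step 4}. Let $a,b$ be cell averages of these $\mu,\nu$, and let $\mu',\nu'$ be given by Proposition \ref{P.up}. Put $\eta:=\frac12N^{-2}$, and let $\Sigma_\eta$ be defined like $\Sigma$ with the kernel $\log\max\{|e^{\ri x}-e^{\ri y}|,\eta\}$. Then $\Sigma\le\Sigma_\eta$, and $\Sigma_\eta$ is $\frac2\eta$-Lipschitz. Since $|e^{\ri a_i}-e^{\ri a_j}|\ge\eta$ for $1\le i<j\le N$, and $\log\eta<0$, we have
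\[
\Sigma(\mu')\le\Sigma_\eta(\mu_a)+\frac2\eta\bd(\mu',\mu_a)\le\frac2{N^2}\log D(a)+\frac CN .
\]
The same holds for $\nu'$ and $b$. So \eqref{SN} and Proposition \ref{P.up} yield
\[
F_N(T;a,b)\le\calG_T(\mu',\nu')+C\,\frac{\log N}N=\calF_T(\mu',\nu')+C\,\frac{\log N}N .
\]
The measures $\mu_a,\mu'$ are within $C/N$ of $\mu_A$, and $\mu_b,\nu'$ are within $C/N$ of $\mu_B$. The Lipschitz bounds on $F_N$ and $\calF_T$ now complete the proof of \eqref{rate}.
\end{proof}

\begin{remark}
If $\mu_{A_N}\to\mu$ and $\mu_{B_N}\to\nu$, then $F_N(T;A_N,B_N)\to\calF_T(\mu,\nu)$. When $\mu$ or $\nu$ has an atom, as for the disc, \eqref{G} has the form $\infty-\infty$. The limit is then $\lim_{s\to0}\calG_T(\mu*\gamma_s,\nu*\gamma_s)$.
\end{remark}

\section{Convergence of the Holonomy}\label{S6}

Fix $0<t<T$. Under the Yang--Mills measure, the holonomy $U_t$ along a simple loop that cuts the cylinder into two cylinders of areas $t$ and $T-t$ has, up to conjugation, the density
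\begin{equation}\label{bridge}
\frac{Z_N(t;A,U)\,Z_N(T-t;U,B)}{Z_N(T;A,B)}
\end{equation}
with respect to Haar measure \cite{Levy03}. This is also the law at time $t$ of the Brownian bridge between the classes of $A$ and $B$. For $A=I$, it describes any simple loop enclosing area $t$ in a disc with boundary holonomy $B$. For $\xi\in\calP$, define
\[
I^{\mu,\nu}(\xi):=\calF_T(\mu,\nu)-\calF_t(\mu,\xi)-\calF_{T-t}(\xi,\nu)-\Sigma(\xi).
\]
We first show that this functional is coercive.

\begin{lemma}\label{L.coer}
For all $\mu,\nu\in\calP$, the function $I=I^{\mu,\nu}$ is nonnegative and has a unique zero $m_t^*[\mu,\nu]$. Moreover,
\begin{equation}\label{coer}
\bd(\xi,\xi')^5\le C\big(I(\xi)+I(\xi')\big)\qquad\text{for all }\xi,\xi'\in\calP .
\end{equation}
If $\mu,\nu$ have finite energy, then $m_t^*[\mu,\nu]$ is the value at time $t$ of any minimizer of \eqref{B}.
\end{lemma}
\begin{proof}
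{\bf Step 1}. Suppose that $\mu,\nu$ have finite energy. By \eqref{id},
\[
2I(\xi)=\calS_t(\mu,\xi)+\calS_{T-t}(\xi,\nu)-\calS_T(\mu,\nu).
\]
Concatenating paths shows that $I\ge0$. Splitting a minimizer at time $t$ shows that $I$ vanishes at its value there.

{\bf Step 2}. To prove \eqref{coer} for such $\mu,\nu$, we may assume that $I(\xi)+I(\xi')\le\delta$ for some $\delta\in(0,1]$. Concatenating minimizers, we find admissible pairs $(m,w)$ and $(m',w')$ from $\mu$ to $\nu$ with $m_t=\xi$, $m'_t=\xi'$ and
\[
\calB(m,w)=\calS_T(\mu,\nu)+2I(\xi),\qquad\calB(m',w')=\calS_T(\mu,\nu)+2I(\xi').
\]
Their midpoint is admissible, so its action is at least $\calS_T(\mu,\nu)$. The function $w^2/m$ is convex, and for $y,y'\ge0$,
\[
\frac{y^3+y'^3}2-\Big(\frac{y+y'}2\Big)^3=\frac38(y+y')(y-y')^2\ge\frac38|y-y'|^3 .
\]
It follows that
\begin{equation}\label{L3}
\int_0^T\!\!\int_\bbT|m-m'|^3\le\frac8{\pi^2}\,\delta\le\delta .
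\end{equation}

{\bf Step 3}. By \eqref{id}, $\calB(m,w)\le C-\Sigma(\mu)-\Sigma(\nu)$. By \eqref{id} and $\Sigma\le0$, the action of $(m,w)$ is at least $-\Sigma(\mu)-C$ on $[0,t/2]$ and at least $-\Sigma(\nu)-C$ on $[t,T]$. Hence its action on $[t/2,t]$ is at most $C$, whatever $\mu$ and $\nu$ are. The same is true of $(m',w')$.

Let $h:=\frac t2\delta^{2/5}$. By \eqref{L3}, there is $s\in[t-h,t]$ with $\|m_s-m'_s\|_{L^3}^3\le\delta/h$. Then \eqref{hol} gives
\[
\bd(\xi,\xi')\le C\sqrt h+C(\delta/h)^{1/3}\le C\delta^{1/5},
\]
which proves \eqref{coer}.

{\bf Step 4}. On measures $\xi$ of finite energy, Theorem \ref{T.main} gives
\begin{equation}\label{Ilip}
|I^{\mu,\nu}(\xi)-I^{\mu',\nu'}(\xi)|\le C\big(\bd(\mu,\mu')+\bd(\nu,\nu')\big).
\end{equation}
On all other measures, $I=\infty$. By density, \eqref{coer} and $\inf I=0$ hold for every $(\mu,\nu)$. The infimum is attained because $I$ is lower semicontinuous, and the zero is unique by \eqref{coer}.
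\end{proof}

\begin{theorem}\label{T.hol}
There are $C,c>0$ depending only on $t$ and $T$ such that, for all $N\ge2$, $A,B\in U(N)$ and $r>0$, a matrix $U_t$ with density \eqref{bridge} satisfies
\[
\mathbb P\big(\bd(\mu_{U_t},m_t^*[\mu_A,\mu_B])\ge r\big)\le\exp\big(CN\log N-cN^2r^5\big).
\]
Moreover,
\[
\bd(m_t^*[\mu,\nu],m_t^*[\mu',\nu'])^5\le C\big(\bd(\mu,\mu')+\bd(\nu,\nu')\big).
\]
In particular, if $\mu_{A_N}\to\mu$ and $\mu_{B_N}\to\nu$, then $\frac1N\tr U_t^k\to\int e^{\ri kx}dm_t^*[\mu,\nu]$ in probability for every $k\in\bbZ$.
\end{theorem}
\begin{proof}
The second estimate follows from \eqref{coer} and \eqref{Ilip}. For the first, we smooth the empirical measure, as is customary for Coulomb gases \cite{MMS}. Given $x\in\bbT^N$, let $\xi_x$ be the convolution of $\mu_x$ with the Poisson kernel whose Fourier coefficients are $\kappa^{|k|}$, where $\kappa:=1-1/N$. Then $\bd(\xi_x,\mu_x)\le C\log N/N$. Since
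\[
|1-\kappa^2e^{\ri y}|^2=(1-\kappa^2)^2+\kappa^2|1-e^{\ri y}|^2,
\]
we also have
\[
N^2\Sigma(\xi_x)=\sum_{i,j}\log|1-\kappa^2e^{\ri(x_i-x_j)}|\ge\log D(x)^2-CN\log N .
\]
By \eqref{W1} and Theorem \ref{T.main}, the density of the eigenangles of $U_t$ with respect to the uniform law on $\bbT^N$ is therefore at most
\[
\exp\big(CN\log N-N^2I^{\mu_A,\mu_B}(\xi_x)\big).
\]
We may assume that $r\le\pi$. If $\bd(\mu_x,m_t^*[\mu_A,\mu_B])\ge r$, then \eqref{coer} gives $I^{\mu_A,\mu_B}(\xi_x)\ge cr^5-C\log N/N$. Integrating over such $x$ finishes the proof.
\end{proof}

We finally turn to the unconditioned process.

\begin{corollary}\label{C.ldp}
Let $(U_t)$ be the Brownian motion on $U(N)$ with generator $\frac1{2N}\Delta_G$, started from $A_N$, and suppose that $\mu_{A_N}\to\mu$. Then $(\mu_{U_t})_{t\in[0,T]}$ satisfies the large deviation principle in $C([0,T];\calP)$ with speed $N^2$. The good rate function is infinite unless $m_0=\mu$, and in that case it equals
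\[
\sup_{0=t_0<\dots<t_n=T}\ \sum_{k=1}^n\Big(-\Sigma(m_{t_k})-\calF_{t_k-t_{k-1}}(m_{t_{k-1}},m_{t_k})\Big).
\]
The single measure $\mu_{U_T}$ satisfies the large deviation principle with the rate function $\nu\mapsto-\Sigma(\nu)-\calF_T(\mu,\nu)$.
\end{corollary}
\begin{proof}
Hiai and Petz \cite{HP} proved that the spectral measure of a Haar unitary matrix satisfies the large deviation principle in $\calP$ with speed $N^2$ and rate function $-\Sigma$. The spectra of $U_{t_1},\dots,U_{t_n}$ have the joint density $\prod_kZ_N(t_k-t_{k-1};U_{t_{k-1}},U_{t_k})$ with respect to the spectra of $n$ independent Haar matrices. By Theorem \ref{T.main}, $N^{-2}$ times the logarithm of this density converges uniformly to a bounded continuous function of the spectral measures. Varadhan's lemma gives the principle for each partition, with the displayed sum as rate function. The case $n=1$ is the last claim.

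Next let $f(x)$ be $\cos kx$ or $\sin kx$. By It\^o's formula and \eqref{gen}, $\int f\,d\mu_{U_t}$ is the sum of a $\frac{k^2}2$-Lipschitz process and a martingale whose bracket grows at rate at most $k^2/N^2$. By a time change and Schilder's theorem, it is exponentially tight in $C([0,T])$ at speed $N^2$. These countably many functions determine the topology of the compact space $\calP$, so the measure-valued process is exponentially tight. We conclude by the Dawson--G\"artner theorem and the inverse contraction principle \cite[Theorems 4.6.1 and 4.2.4]{DZ}.
\end{proof}

\section{Open problems}\label{S7}

The results above leave several questions unanswered.
\begin{enumerate}
\item The error $\log N/N$ in Theorem \ref{T.main} is uniform in the holonomies. What is the optimal uniform rate? Under which conditions on $\mu_A$ and $\mu_B$ is there an expansion in powers of $1/N$?
\item The exponent $1/5$ in Theorem \ref{T.hol} comes from interpolating \eqref{hol} with \eqref{L3}. Is the true distance of order $1/N$, up to logarithms?
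\item Theorem \ref{T.hol} treats simple loops in the disc. Can the reduction of \cite{DN,Hall} be carried out with a prescribed boundary holonomy, so as to give the whole master field?
\item Do similar formulas hold for the other classical groups, and for a sphere with three holes? In the latter case, the problem no longer reduces to one Brownian bridge.
\end{enumerate}

\appendix
\section{Proof of Lemma \ref{L.cell}}\label{AA}

Since $\mu\in\calP_N$, we have $Q(s+r)-Q(s)\ge r/N$ for $0\le r\le1$. This gives $a_{i+1}-a_i\ge N^{-2}$. The oscillations of $Q$ on $I_1,\dots,I_N$ add up to at most $2\pi$, so $\bd(\mu_a,\mu)\le2\pi/N$.

For $y>0$, let $f(y):=\log\sin(\min\{y,\pi\}/2)$. This function is nonpositive and nondecreasing, and
\[
\log|e^{\ri y}-1|=\log2+f(y)+f(2\pi-y)\qquad\text{for }0<y<2\pi .
\]
Put
\[
H(r):=\int_0^1f(Q(s+r)-Q(s))\,ds,\qquad H_k:=\frac1N\sum_{i=1}^Nf(a_{i+k}-a_i).
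\]
By periodicity,
\[
\Sigma(\mu)=\log2+2\int_0^1H(r)\,dr,\qquad\frac2{N^2}\log D(a)=\frac{N-1}N\log2+\frac2N\sum_{k=1}^{N-1}H_k .
\]
The function $H$ is nonpositive and nondecreasing. It vanishes for $r\ge1$, and $H(r)\ge\log(r/(\pi N))$ for $r\le1$.

For $s\in I_{i-1}$, we have $Q(s)\le a_i$ and $Q(s+\frac{k+2}N)\ge a_{i+k}$. Hence $H_k\le H(\frac{k+2}N)$. For $s\in I_{i+1}$ the reverse inequalities hold with $k-2$ in place of $k+2$, so $H_k\ge H(\frac{k-2}N)$ when $k\ge3$. Also $H_1,H_2\ge f(N^{-2})\ge-C\log N$. Comparing sums with integrals, we obtain
\[
\int_0^1H-C\,\frac{\log N}N\le\frac1N\sum_{k=1}^{N-1}H_k\le\int_0^1H+\int_0^{3/N}|H| .
\]
The last integral is at most $C\log N/N$, and the lemma follows. \qed

\section{Proof of Lemma \ref{L.pauli}}\label{AB}

Let $\Lambda:=\bbZ+\frac{N-1}2$. The functions $e^{\ri kx}$ with $k\in\Lambda$ form an orthogonal basis of the one-particle space. Write the one-particle density matrix of $\Psi$ as $\sum_ln_l|v_l\rangle\langle v_l|$, with $(v_l)$ orthonormal. Antisymmetry gives $0\le n_l\le1$, and
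\[
\sum_ln_l|v_l|^2=Nm,\qquad\sum_ln_l\|v_l'\|_{L^2}^2=\int_{\bbT^N}|\nabla\Psi|^2 .
\]
Let $\zeta:=\sqrt{\gamma_s}$. Then $\|\zeta\|_{L^2}=1$, and the Cauchy--Schwarz inequality applied to the sum defining $\gamma_s$ gives
\[
\|\zeta'\|_{L^2}^2\le\frac14\int_\bbR\frac{(g_s')^2}{g_s}=\frac1{4s}.
\]
For $y\in\bbT$ and $k\in\Lambda$, set
\[
n(y,k):=\sum_ln_l\Big|\int_\bbT v_l(x)\zeta(x-y)e^{-\ri kx}dx\Big|^2 .
\]
Bessel's inequality gives $0\le n(y,k)\le1$. By Parseval's identity,
\[
M(y):=\sum_kn(y,k)=2\pi N\,(m*\gamma_s)(y),
\]
and, since $\int_\bbT\zeta\zeta'=0$,
\begin{equation}\label{pars}
\frac1{2\pi}\int_\bbT\sum_kk^2n(y,k)\,dy=\int_{\bbT^N}|\nabla\Psi|^2+N\|\zeta'\|_{L^2}^2 .
\end{equation}

For fixed $y$, consider the function on $\bbR$ that equals $n(y,k)$ on $[k-\frac12,k+\frac12)$. It takes values in $[0,1]$ and has integral $M(y)$. So its second moment is at least that of the indicator of $[-M(y)/2,M(y)/2]$, that is,
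\[
\sum_k\Big(k^2+\frac1{12}\Big)n(y,k)\ge\frac{M(y)^3}{12}.
\]
Thus the left-hand side of \eqref{pars} is at least $\frac{\pi^2}3N^3\int_\bbT(m*\gamma_s)^3-\frac N{12}$, which proves the lemma. \qed

\end{document}
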